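# Spectral theory of Yang–Baxter dynamics with applications to disordered Heisenberg and XYZ chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin chains built from a unitary R-matrix of difference form, with arbitrarily strong integrable disorder. We prove that their dynamics is conjugate to that of the clean chain, and that their thermal Liouvilleans have no singular continuous spectrum. For a class containing the disordered Heisenberg and XYZ chains, we also prove return to equilibrium and the absence of localized integrals of motion.

**Contents.** 1. Introduction. 2. Chains and equilibrium states. 3. Transfer automorphisms. 4. Removal of the disorder. 5. The boost and decay. 6. Frozen vectors. 7. Absence of eigenvalues. 8. Applications. 9. Appendix.

## 1. Introduction

An isolated infinite quantum system is expected to forget a local disturbance of its thermal state. If $\alpha_t$ is the dynamics and $\omega$ is a KMS state, this property is called return to equilibrium [Ro]:
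$$\lim_{|t|\to\infty}\varphi(\alpha_t(A))=\omega(A)\tag{1.1}$$
for every observable $A$ and every state $\varphi$ normal with respect to $\omega$. It holds if the Liouvillean $L$, the generator of $\alpha_t$ in the GNS representation, is absolutely continuous on the orthogonal complement of the equilibrium vector $\Omega$.

The classical results concern free systems and their local perturbations. They include the XY chain [Ro, AB], locally perturbed Fermi gases [BM], and small systems coupled to free fields [JP, BFS]. For general translation invariant interactions, Ampelogiannis and Doyon [AD] proved ergodicity along almost every space-time ray. Their theorem does not decide the time axis itself, where ergodicity can fail.

Disorder can destroy (1.1). The XY chain in a random field is localized [HSS], and Imbrie [Im] constructed localized integrals of motion for an interacting chain, under an assumption on level statistics.

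A natural test case for the opposite behaviour comes from inhomogeneous transfer matrices [AJ, KZ]. With $P_{xy}$ the exchange of the spins at $x$ and $y$, the simplest example is
$$H^\xi=\sum_{x\ \mathrm{odd}}\frac{P_{x-1,x}+P_{x,x+1}+\xi_x^2\,P_{x-1,x+1}+i\xi_x\,[P_{x-1,x},P_{x,x+1}]}{1+\xi_x^2},\tag{1.2}$$
where the real numbers $\xi_x$ are random. Essler, van den Berg and Gritsev [EBG] found ballistic transport in such chains. Agrawal, Gopalakrishnan and Vasseur [AGV] used generalized hydrodynamics to predict slow relaxation of local observables. These arguments do not prove (1.1), since ballistic transport can coexist with localized integrals of motion (Example 5 below).

We prove (1.1) for the chain (1.2), for **every** real sequence $\xi$ and every finite inverse temperature. This is part of a general theory, whose assumptions are stated precisely in Sections 2 and 7:

a) The chain comes from a real analytic, unitary, regular solution $R(u)$ of the Yang–Baxter equation of difference form.

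b) The inhomogeneities $\xi_x$ vanish on a set with bounded gaps, and the resulting finite range interaction is bounded.

c) Either $R$ first degenerates on the imaginary axis to a matrix of rank one, or it approaches a scalar along a real sequence.

Under a) and b), we construct an automorphism $\gamma$ of the quasi-local algebra that conjugates the disordered dynamics to the clean one (Theorem 4.1):
$$\alpha^\xi_t=\gamma^{-1}\alpha_t\,\gamma .$$
We then determine the spectral subspaces (Theorem 6.2). If $L_2$ generates the flow of the total energy current of the clean chain, then
$$\mathcal H_{\rm pp}(L)=\ker L_2,\qquad \mathcal H_{\rm ac}(L)=(\ker L_2)^\perp,\qquad \mathcal H_{\rm sc}(L)=\{0\}.$$
Neither statement requires a symmetry, a crossing relation or a Bethe ansatz. Under c), we prove that $\ker L_2=\mathbb C\Omega$ (Theorem 7.1).

The conjugacy is an operator algebraic form of Baxter's $Z$-invariance [Ba1]. The conjugate operator is the boost of Tetel'man [Te] and Sogo and Wadati [SW]. It does not preserve the thermal state, but the error this causes at time $t$ is only of order $t^{1/2}$.

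There are limits to these results. The disorder is of the integrable kind, and nothing is claimed for generic disorder. R-matrices that are not of difference form, such as that of the Hubbard chain, are not covered. Condition c) is sufficient, but we do not characterize the R-matrices for which $\ker L_2=\mathbb C\Omega$.

## 2. Chains and equilibrium states

Let $V=\mathbb C^d$ and let $P$ be the flip on $V\otimes V$. Let $\mathfrak A=\bigotimes_{\mathbb Z}\operatorname{End}V$ be the quasi-local algebra, $\mathfrak A_I$ the algebra of a set $I\subset\mathbb Z$, and $\mathfrak A_{\rm loc}$ the local elements. The shift to the right is denoted by $\tau$. We write $\operatorname{Ad}M\,(X)=MXM^{-1}$.

**Hypothesis (a).** The function $R$ is real analytic on $\mathbb R$, with values in the unitary operators on $V\otimes V$. With $\check R=PR$, it satisfies
$$R(0)=P,\qquad \check R(u)\check R(-u)=1,$$
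$$R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v).\tag{2.1}$$

This is assumed throughout. Put $h=-i\check R'(0)$, and let $h_x$ be $h$ acting on the sites $x,x+1$. The clean dynamics $\alpha_t$ is generated by $\delta=i\sum_x[h_x,\cdot\,]$.

Let $\xi$ be a real sequence that vanishes on a set $Z\ni0$. We assume that $Z$ meets every interval of some fixed length. For consecutive points $z<z'$ of $Z$, set
$$N_z(u)=R_{z,z'}(u-\xi_{z'})\cdots R_{z,z+1}(u-\xi_{z+1}),\qquad H_z=-iN_z(0)^{-1}N_z'(0).\tag{2.2}$$

**Hypothesis (b).** $\sup_{z\in Z}\|H_z\|<\infty$.

This holds for every bounded $\xi$, and for every $\xi$ when $R'$ is bounded. The disordered dynamics $\alpha_t^\xi$ is generated by $\delta^\xi=i\sum_z[H_z,\cdot\,]$. For $\xi=0$ it equals $\alpha_t$.

Let $a$ label an auxiliary copy of $V$, and define the monodromy
$$M^\xi_{[m,n]}(u)=R_{an}(u-\xi_n)\cdots R_{am}(u-\xi_m).$$
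For $m,n\in Z$ we have
$$-iM^\xi_{[m,n]}(0)^{-1}\,\partial_uM^\xi_{[m,n]}(0)=h_{am}+\sum_{z\in Z,\ m\le z<n}H_z .$$
Indeed, the block $(z,z']$ contributes $H_z$ with $a$ in place of $z$, conjugated by the factors of index at most $z$. The factor $R_{az}(0)=P_{az}$ replaces $a$ by $z$, and the other factors commute with the result. Hence, for local $A$ and a sufficiently large interval,
$$\operatorname{Ad}M^\xi_{[m,n]}(u)\,(A)=\operatorname{Ad}M^\xi_{[m,n]}(0)\,(A+u\,\delta^\xi A)+O(u^2).\tag{2.3}$$

Fix $\beta\in\mathbb R$. For $\beta=0$, "KMS state" means the trace. We use four standard facts.

**(F1)** [BR, §6.2.1] The derivation of a bounded finite range interaction has $\mathfrak A_{\rm loc}$ as a core and generates a group of automorphisms. For local $A$, the evolved element lies within $Ce^{v|t|-\ell}$ of $\mathfrak A_{[-\ell,\ell]}$, for some $v\ge1$. A product of $k$ derivations from a fixed finite family of this kind, applied to $A$, has norm at most $C_AC^kk!$.

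**(F2)** [Ar], [BR, Theorem 6.2.47] The clean chain has a unique $\beta$-KMS state $\omega$. It is shift invariant, and
$$|\omega(XY)-\omega(X)\omega(Y)|\le Ce^{-cr}\|X\|\|Y\|,\qquad X\in\mathfrak A_{\le0},\ Y\in\mathfrak A_{\ge r}.\tag{2.4}$$
Local elements $A$ are entire analytic for $\alpha$. The element $\alpha_z(A)$ lies within $Ce^{-\ell}$ of $\mathfrak A_{[-\ell,\ell]}$, locally uniformly in $z\in\mathbb C$.

**(F3)** The state $\omega$ is a vector state in the GNS representation of a product state $\omega_-\otimes\omega_+$ on $\mathfrak A_{\le0}\otimes\mathfrak A_{\ge1}$. To see this, take KMS states of the two half chains, restore the bounded term $h_0$ by [BR, §5.4.1], and use uniqueness.

**(F4)** [BR, Theorem 5.3.15] For local $Y$,
$$-i\beta\,\omega(Y^*\delta Y)\ \ge\ \omega(Y^*Y)\log\frac{\omega(Y^*Y)}{\omega(YY^*)} .$$

Let $(\mathcal H,\Omega)$ be the GNS space and vector of $\omega$. We omit the representation from the notation. The Liouvillean $L$ and the unitary shift $U$ are defined by
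$$e^{itL}A\Omega=\alpha_t(A)\Omega,\qquad UA\Omega=\tau(A)\Omega .$$
By uniqueness of the KMS state, every automorphism that commutes with $\alpha$ preserves $\omega$.

## 3. Transfer automorphisms

In this section $\xi=0$. We show that conjugation by the monodromy converges in norm on the infinite chain. Limits of such products of gates were studied in [KM], and for constant R-matrices in [CL]. Quasi-locality of transfer matrix charges in the Hilbert–Schmidt norm is reviewed in [IMPZ].

For a list $\mathbf u=(u_1,\dots,u_r)$, let $W=V^{\otimes r}$ be the auxiliary space and put
$$\Lambda_x(\mathbf u)=R_{a_1x}(u_1)\cdots R_{a_rx}(u_r),\qquad M_{[m,n]}(\mathbf u)=\Lambda_n(\mathbf u)\cdots\Lambda_m(\mathbf u).$$
Thus $M_I(\mathbf u)$ is the ordered product of the $r$ single monodromies. Equation (2.1) gives
$$\check R(u-v)\,M_I(u,v)=M_I(v,u)\,\check R(u-v),\tag{3.1}$$
where $\check R$ acts on $W$. It also gives
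$$R_{a,x+1}(u-v)R_{ax}(u)\check R_{x,x+1}(v)=\check R_{x,x+1}(v)R_{a,x+1}(u)R_{ax}(u-v).$$
Differentiation at $v=0$ yields Sutherland's equation [Su], which extends to lists by the Leibniz rule:
$$i[h_x,\Lambda_{x+1}\Lambda_x]=\Lambda_{x+1}\Lambda_x'-\Lambda_{x+1}'\Lambda_x .$$
Here the prime is the derivative under a common shift of the $u_j$. Let $M^{(x)}$ denote $M=M_{[m,n]}$ with its factor $\Lambda_x$ differentiated. Then
$$i[h_x,M]=M^{(x)}-M^{(x+1)},\qquad m\le x<n.\tag{3.2}$$

Call an open rectangle $D=\{|\operatorname{Re}u|<p,\ |\operatorname{Im}u|<q\}$ *admissible* if $R$ extends holomorphically to $2D$. Every compact real interval lies in an admissible rectangle. By analytic continuation, (3.1) and (3.2) hold for parameters in $D$. On $2D$ we have $\check R(u)\check R(-u)=1$ and $R(u)^*=R(\bar u)^{-1}$.

**Lemma 3.1.** *Let $D$ be admissible and $u\in D$. Then $G=\check R(u-\bar u)$ is positive definite, and $G^{1/2}\Lambda_x(u,\bar u)G^{-1/2}$ is unitary.*

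**Proof.** For $iy\in2D$ we have $\check R(iy)^*=\check R(-iy)^{-1}=\check R(iy)$. This matrix is invertible and equals $1$ at $y=0$, so it is positive definite. For $\Lambda=\Lambda_x(u,\bar u)$ we have $(\Lambda^*)^{-1}=\Lambda_x(\bar u,u)$. Hence (3.1) reads $\Lambda^*G\Lambda=G$. ∎

**Lemma 3.2.** *Let $D$ be admissible, and let $\mathbf u=(u)$ or $\mathbf u=(u,-u)$. Let $X(u)\in\operatorname{End}W\otimes\mathfrak A_{[m,k]}$ be holomorphic on $D$. Then*
$$X_n(u)=\operatorname{Ad}M_{[k+1,n]}(\mathbf u)\,(X(u))$$
*converges in norm as $n\to\infty$, locally uniformly on $D$. The limit acts trivially on $W$. Each Taylor coefficient of $X_n$ at $0$ is independent of $n$ for large $n$.*

**Proof.** We first bound the sequence. Introduce further auxiliary spaces with parameters $\bar{\mathbf u}$. Their monodromy over $[k+1,n]$ commutes with $X(u)$. Therefore
$$X_n(u)=\operatorname{Ad}M_{[k+1,n]}(\mathbf u,\bar{\mathbf u})\,(X(u)).$$
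By Lemma 3.1, the monodromy of $(u,\bar u)$ is conjugate to a unitary by an auxiliary matrix independent of $n$. The same is true of $(u,-u,\bar u,-\bar u)$, after exchanging the two middle entries by (3.1). These auxiliary matrices are continuous in $u$. So $X_n$ is locally bounded on $D$, uniformly in $n$.

Let $E$ be the normalized partial trace over $W$, and let $r$ be the length of $\mathbf u$. The element $EX_n$ commutes with $\Lambda_x$ for $x>n$. Hence
$$X_{n+1}-X_n=(\operatorname{Ad}\Lambda_{n+1}-1)(1-E)X_n,$$
$$(1-E)X_{n+r}=(1-E)\operatorname{Ad}M_{[n+1,n+r]}\,\big((1-E)X_n\big).$$
At $u=0$, conjugation by $M_{[n+1,n+r]}$ moves the auxiliary factors to the sites $n+1,\dots,n+r$. The second identity therefore shows that the order of vanishing of $(1-E)X_n$ at $0$ increases by at least one every $r$ steps. By the first identity, the Taylor coefficients of $X_n$ stabilize.

Vitali's theorem for Banach space valued functions now gives the convergence. All Taylor coefficients of $(1-E)\lim X_n$ vanish, so the limit acts trivially on $W$. ∎

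If $A\in\mathfrak A_{[m,k]}$, the factors $\Lambda_x$ with $x<m$ cancel in $\operatorname{Ad}M_{[-n,n]}(u)(A)$. By Lemma 3.2 we may define
$$T_u(A)=\lim_{n\to\infty}\operatorname{Ad}M_{[-n,n]}(u)\,(A),\qquad u\in\mathbb R.\tag{3.3}$$
These conjugations are isometric, so the limit exists for all $A\in\mathfrak A$.

**Proposition 3.3.** *The maps $T_u$ are commuting automorphisms of $\mathfrak A$, and*
$$T_u\mathfrak A_{\ge x}\subset\mathfrak A_{\ge x},\qquad T_u^{-1}\mathfrak A_{\le x}\subset\mathfrak A_{\le x}.\tag{3.4}$$
*For local $A$, the function $u\mapsto T_u(A)$ is real analytic, its Taylor coefficients at $0$ are local, and $T_u(A)=\tau(A+u\,\delta A)+O(u^2)$.*

**Proof.** Each $T_u$ is a unital $*$-endomorphism satisfying the first inclusion. The matrix $R^{-1}$ also satisfies (a), and $M_I(u)^{-1}$ is its monodromy on the reflected lattice. So $\operatorname{Ad}M_{[-n,n]}(u)^{-1}$ converges on $\mathfrak A$ to an endomorphism that preserves each $\mathfrak A_{\le x}$. Since the conjugations are isometric, the two limits are inverse to each other.

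For the same reason, $\operatorname{Ad}M_{[-n,n]}(u,v)(A)$ tends to $T_uT_v(A)$. This limit commutes with auxiliary matrices, so (3.1) gives $T_uT_v=T_vT_u$. The last assertions follow from Lemma 3.2 and (2.3). ∎

**Lemma 3.4.** *Assume (b). Let $\pi$ be a $*$-endomorphism of $\mathfrak A$ such that*
$$\tau^{-1}T_u\,\pi(A)=\pi(A)+u\,\pi(\delta^\xi A)+o(u)$$
*for all local $A$. Then $\alpha_t\pi=\pi\alpha_t^\xi$.*

**Proof.** Define $CX=\lim_{u\downarrow0}u^{-1}(\tau^{-1}T_uX-X)$ whenever the limit exists. This operator extends $\delta|_{\mathfrak A_{\rm loc}}$. Since $\tau^{-1}T_u$ is isometric, $\|(1-C)X\|\ge\|X\|$.

Let $X$ be in the domain of $C$. By (F1), there are local $A_j$ with $(1-\delta)A_j\to(1-C)X$. Then $A_j\to X$ and $\delta A_j\to CX$. So $C$ is contained in the generator $\bar\delta$ of $\alpha$.

Thus $\bar\delta\pi=\pi\delta^\xi$ on local elements, and hence on the domain of the generator of $\alpha^\xi$. It follows that $\alpha_{t-s}\pi\alpha_s^\xi(A)$ is constant in $s$. ∎

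Taking $\xi=0$ and $\pi=T_v$, we see that **each $T_v$ commutes with $\alpha$ and preserves $\omega$**.

## 4. Removal of the disorder

For $X\in\operatorname{End}V$, acting on the auxiliary space, put
$$\iota_u(X)=\lim_{n\to\infty}\operatorname{Ad}M_{[0,n]}(u)\,(X).$$
By Lemma 3.2, this is a unital $*$-homomorphism into $\mathfrak A_{\ge0}$. Its range commutes with $T_u\mathfrak A_{\ge0}$. The range of $\iota_0$ is $\mathfrak A_{\{0\}}$.

In the same way,
$$\iota_{u,v}(X\otimes Y):=\iota_u(X)\,T_u\iota_v(Y)=\lim_{n\to\infty}\operatorname{Ad}M_{[0,n]}(u,v)\,(X\otimes Y).$$
Passing to the limit in (3.1) gives
$$\iota_{u,v}=\iota_{v,u}\circ\operatorname{Ad}\check R(u-v).\tag{4.1}$$

Define automorphisms $\sigma_x$, for $x\in\mathbb Z$, by $\sigma_0=\mathrm{id}$ and $\sigma_{x+1}=\sigma_xT_{\xi_x}$. For $y>x$, the range of $\sigma_y\iota_{\xi_y}$ lies in $\sigma_xT_{\xi_x}\mathfrak A_{\ge0}$. It therefore commutes with the range of $\sigma_x\iota_{\xi_x}$. So there is a unital $*$-endomorphism $\gamma$ of $\mathfrak A$ whose restriction to the site $x$ is $\sigma_x\iota_{\xi_x}$.

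**Theorem 4.1.** *Under (a) and (b), the map $\gamma$ is an automorphism, and $\alpha_t^\xi=\gamma^{-1}\alpha_t\gamma$ for all $t$.*

**Proof.** Fix $u\in\mathbb R$ and an interval $[m,n]$. For $m\le x\le n+1$, define a $*$-homomorphism $\Gamma_x:\operatorname{End}V_a\otimes\mathfrak A_{[m,n]}\to\mathfrak A$ as follows:

- on a site $y<x$, it is $\sigma_y\iota_{\xi_y}$;
- on the auxiliary factor, it is $\sigma_x\iota_u$;
- on a site $y\ge x$, it is $T_u\sigma_y\iota_{\xi_y}$.

These ranges commute, because this is the construction of $\gamma$ with $u$ inserted into the sequence before $\xi_x$.

The maps $\Gamma_x$ and $\Gamma_{x+1}$ differ only on the pair $(a,x)$. There they equal $\sigma_x\iota_{u,\xi_x}$ and $\sigma_x\iota_{\xi_x,u}\circ\operatorname{Ad}P$, respectively. By (4.1),
$$\Gamma_x=\Gamma_{x+1}\circ\operatorname{Ad}R_{ax}(u-\xi_x).$$
Iterating, we obtain for $A\in\mathfrak A_{[m,n]}$
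$$T_u\gamma(A)=\Gamma_m(A)=\Gamma_{n+1}\big(\operatorname{Ad}M^\xi_{[m,n]}(u)\,(A)\big).\tag{4.2}$$
On elements that act trivially on $a$, the map $\Gamma_{n+1}$ equals $\gamma$ and does not depend on $u$.

Let $B$ be local, and suppose that $[m,n]$ contains a point $z\in Z$ to the right of its support. Then $\operatorname{Ad}M^\xi_{[m,n]}(0)(B)$ acts trivially on $a$, because the factor $P_{az}$ moves the auxiliary part to $z$. Thus
$$\tau\gamma(B)=\gamma\big(\operatorname{Ad}M^\xi_{[m,n]}(0)\,(B)\big).\tag{4.3}$$
Combining (2.3), (4.2) and (4.3), we find
$$T_u\gamma(A)=\tau\gamma(A+u\,\delta^\xi A)+O(u^2).$$
Lemma 3.4 gives $\alpha_t\gamma=\gamma\alpha_t^\xi$.

The map $\gamma$ is injective because $\mathfrak A$ is simple. Its range contains $\mathfrak A_{\{0\}}$, since $\xi_0=0$. The range is invariant under $\tau$ by (4.3).

It is also invariant under $\tau^{-1}$. Given a local $B'$, take an interval containing a point of $Z$ to the left of its support. Then $B=\operatorname{Ad}M^\xi_{[m,n]}(0)^{-1}(B')$ acts trivially on $a$, and (4.2) gives $\tau\gamma(B)=\gamma(B')$. Hence $\gamma$ is onto. ∎

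**Corollary 4.2.** *The unique $\beta$-KMS state of $\alpha^\xi$ is $\omega^\xi=\omega\circ\gamma$. Its Liouvillean $L^\xi$ is unitarily equivalent to $L$, by a unitary that identifies the equilibrium vectors.*

**Remark 4.3.** The automorphism $\gamma$ does not depend on $\beta$. It also identifies the ground states of the two chains and their excitation spectra. It does not have bounded range, so it need not preserve transport coefficients.

## 5. The boost and decay

The boost is the derivation
$$\mathcal D=i\sum_x x\,[h_x,\cdot\,]$$
of $\mathfrak A_{\rm loc}$. Set $\delta_1=\delta$ and $\delta_{n+1}=[\mathcal D,\delta_n]$. The next statement is classical at the formal level [Lu, Te, SW]. We prove the version that we need.

**Proposition 5.1.** *Each $\delta_n$ comes from a translation invariant interaction of finite range. The groups $\alpha^{(n)}$ that they generate commute. As formal power series of maps on $\mathfrak A_{\rm loc}$,*
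$$T_u=\tau\exp\Big(\sum_{n\ge1}\frac{u^n}{n!}\,\delta_n\Big).\tag{5.1}$$

**Proof.** Let $K=\sum_{x=m}^{n-1}xh_x$ and $M=M_{[m,n]}(u)$. By (3.2),
$$i[K,M]=M'+(m-1)M\Lambda_m^{-1}\Lambda_m'-n\,\Lambda_n'\Lambda_n^{-1}M .$$
For $A$ supported in $[m+1,n-1]$ and $X=MAM^{-1}$, it follows that
$$i[K,X]=M(\mathcal DA)M^{-1}+\partial_uX-n\,[\Lambda_n'\Lambda_n^{-1},X].$$
By Lemma 3.2, the last term vanishes to any prescribed order in $u$ when $n$ is large. Hence $\partial_uT_u=[\mathcal D,T_u]$ as formal series.

The series $Q(u)=T_u^{-1}\partial_uT_u$ therefore satisfies $Q'=[\mathcal D,Q]$ and $Q(0)=\delta$. So $Q(u)=\sum_{n\geq 1} u^{n-1}\delta_n/(n-1)!$. Expanding $T_uT_v=T_vT_u$ shows that the coefficients of $T_u$ commute. Hence the $\delta_n$ commute, and (5.1) follows.

Suppose that $\delta_n=i\sum_x[\tau^xq,\cdot\,]$, with $q=q^*$ local. From $[\delta,\delta_n]=0$ we get $\sum_x[\tau^x\delta q,\cdot\,]=0$. Expand $\delta q$ in tensor monomials formed from the identity and a basis of traceless Hermitian matrices. The coefficients in each translation class of non-scalar monomials must sum to zero. Thus $\delta q=c+w-\tau w$, with $c$ scalar and $w=w^*$ local.

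Now $\mathcal D\tau^xq=\tau^x(\mathcal Dq+x\,\delta q)$. Summation by parts shows that $\delta_{n+1}$ has the local density $\mathcal Dq+w$.

Finally, the bound $C_AC^kk!$ in (F1) allows us to expand $\alpha^{(m)}_s\alpha^{(n)}_t(A)$ for small $s,t$, with a radius independent of $A$. So the groups commute. ∎

Each $\alpha^{(n)}$ preserves $\omega$. Let $L_n$ be its generator on $\mathcal H$, so that $L_1=L$. The energy current $j_x=i[h_{x-1},h_x]$ satisfies $\delta h_x=j_x-j_{x+1}$, and the proof above gives $\delta_2=-i\sum_x[j_x,\cdot\,]$.

When the commutator of a generator with a conjugate operator commutes with that generator, correlations decay on the range of the commutator. See Georgescu, Larenas and Soffer [GLS, Propositions 3.8 and 4.1]. We use the same identity. Since $\mathcal D$ need not preserve $\omega$, there is an additional term to estimate.

**Proposition 5.2.** *Fix $n\ge1$ and local $A,B$. For each $T\ge1$ there is $\Phi_T\in\mathcal H$, with $\|\Phi_T\|\le CT^{1/2}$, such that*
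$$\Big|\,t\,\langle A\Omega,e^{itL_n}\delta_{n+1}(B)\Omega\rangle-\langle\Phi_T,e^{itL_n}B\Omega\rangle\Big|\le C,\qquad |t|\le2T.\tag{5.2}$$
*The constant is independent of $T$. In particular,*
$$|\langle A\Omega,e^{itL_n}\delta_{n+1}(B)\Omega\rangle|\le C(1+|t|)^{-1/2}.\tag{5.3}$$

**Proof.** The derivations $\mathcal D$ and $\delta_m$ extend continuously to the Fréchet algebra of elements whose distance to $\mathfrak A_{[-\ell,\ell]}$ decays faster than every power of $\ell$. By (F1), $t\mapsto\alpha^{(n)}_t(B)$ is smooth in this algebra. The derivative of $\alpha^{(n)}_{-t}\mathcal D\alpha^{(n)}_t(B)$ is the constant $\delta_{n+1}B$. Therefore
$$\mathcal D\alpha_t^{(n)}(B)=\alpha_t^{(n)}(\mathcal DB+t\,\delta_{n+1}B).$$
With $X_t=A^*\alpha_t^{(n)}(B)$, the Leibniz rule gives
$$\omega(\mathcal DX_t)=t\,\langle A\Omega,e^{itL_n}\delta_{n+1}(B)\Omega\rangle+O(1).\tag{5.4}$$

We now cut off the boost. Let $\ell=\lceil4vT\rceil$, with $v$ from (F1), and put
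$$K=\sum_xf(x)h_x,\qquad f(x)=\operatorname{sgn}(x)\max\{0,\min(|x|,2\ell-|x|)\}.$$
For $|t|\le2T$ we have $\|[h_x,X_t]\|\le Ce^{2vT-|x|}$. Hence $\mathcal DX_t=i[K,X_t]+O(1)$.

The KMS condition gives $\omega([K,X])=\langle\Psi,X\Omega\rangle$, where
$$\Psi=(K-\alpha_{i\beta}(K))\Omega=-i\int_0^\beta\sum_x\big(f(x)-f(x-1)\big)\,\alpha_{is}(j_x)\Omega\,ds .$$
The $4\ell$ non-zero coefficients have modulus one and sum to zero. We may therefore subtract from each $\alpha_{is}(j_x)$ its mean. By (F2), the covariances of these elements are summable in their separation, uniformly for $s$ between $0$ and $\beta$. Thus $\|\Psi\|^2\le C\ell$.

Taking $\Phi_T=-iA\Psi$ in (5.4) proves (5.2). The choice $T=\max(1,|t|)$ gives (5.3). ∎

The bound (5.3) just fails to be square integrable. We improve it by inserting it into the same identity. A bootstrap of this kind was used for time changes of horocycle flows in [FU].

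**Theorem 5.3.** *For every $n\ge1$, the operator $L_n$ is absolutely continuous on $(\ker L_{n+1})^\perp$. In particular, $\ker L_n\subset\ker L_{n+1}$.*

**Proof.** Let $B_0$ be local, and put $B=\delta_{n+1}B_0$ and $A=\delta_{n+1}B$. By (5.3), the function $g(t)=\langle B\Omega,e^{itL_n}B\Omega\rangle$ is $O((1+|t|)^{-1/2})$.

The Gram kernel of the vectors $e^{itL_n}B\Omega$ is $g(t-s)$. Schur's test therefore gives, for every $\Phi\in\mathcal H$,
$$\int_{-2T}^{2T}|\langle\Phi,e^{itL_n}B\Omega\rangle|^2dt\le\|\Phi\|^2\int_{-4T}^{4T}|g(t)|\,dt\le CT^{1/2}\|\Phi\|^2 .$$
Using this in (5.2), we obtain
$$\int_{T\le|t|\le2T}|\langle A\Omega,e^{itL_n}A\Omega\rangle|^2dt\le CT^{-2}(T^{3/2}+T)\le C'T^{-1/2}.$$
Summation over dyadic $T$ shows that the spectral measure of $A\Omega$ has a square integrable Fourier transform. So $\delta_{n+1}^2(B_0)\Omega\in\mathcal H_{\rm ac}(L_n)$.

It remains to identify the closed span of these vectors. Suppose that $\psi$ is orthogonal to all of them. For local $B_0$, the function $t\mapsto\langle\psi,e^{itL_{n+1}}B_0\Omega\rangle$ is real analytic, and its derivatives of order at least two vanish at $0$. It is also bounded, hence constant. Therefore $\psi\in\ker L_{n+1}$. ∎

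## 6. Frozen vectors

Set $\mathcal K=\ker L_2$. This subspace reduces $L$, and Theorem 5.3 gives $L_n\mathcal K=0$ for all $n\ge2$. We call its elements *frozen*, because their orbits will be shown not to spread in space.

Let $F_u$ be the unitary defined by $F_uA\Omega=\tau^{-1}T_u(A)\Omega$.

**Lemma 6.1.** *For $\psi\in\mathcal K$ and all $u\in\mathbb R$,*
$$e^{iuL}\psi=F_u\psi=F_{-u}^{-1}\psi.\tag{6.1}$$

**Proof.** We may assume that $\psi$ has compact spectral support for $L$. For local $A$, the function
$$u\mapsto\langle e^{iuL}\psi,F_uA\Omega\rangle$$
is real analytic on $\mathbb R$.

By (5.1), each Taylor coefficient of $\tau^{-1}T_u(A)-e^{u\delta}A$ is a finite sum of terms $\delta_nB$, with $n\ge2$ and $B$ local. The corresponding vectors are orthogonal to $\mathcal K$. So our function has the Taylor series of the constant $\langle e^{iuL}\psi,e^{iuL}A\Omega\rangle=\langle\psi,A\Omega\rangle$.

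It follows that $F_u^*e^{iuL}\psi=\psi$, which is the first equality. For the second, apply the first to $e^{iuL}\psi$ with parameter $-u$. ∎

**Theorem 6.2.** *Under (a), for every $\beta\in\mathbb R$,*
$$\mathcal H_{\rm pp}(L)=\mathcal K,\qquad \mathcal H_{\rm ac}(L)=\mathcal K^\perp .$$
*If (b) also holds, then $L^\xi$ has no singular continuous spectrum.*

**Proof.** By Theorem 5.3 and Corollary 4.2, it suffices to show that $L$ has pure point spectrum on $\mathcal K$.

We first note a compactness property. For each $k$, the functionals
$$\mathfrak A_{\ge-k}\ni Y\mapsto\omega(XY),\qquad X\in\mathfrak A_{\le k},\quad\|X\|\le1,\tag{6.2}$$
form a relatively compact set in norm. Indeed, by (F3), $\omega$ is a norm limit of functionals $(\omega_-\otimes\omega_+)(C^*\cdot C)$ with $C$ local. For each of these, the bilinear form in $(X,Y)$ has finite rank. This follows by expanding $C$, and the parts of $X$ and $Y$ that cross the bond $(0,1)$, in finite tensor bases.

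Suppose that a unit vector $\psi\in\mathcal K$ has a continuous spectral measure. Write $\psi_u=e^{iuL}\psi$. Choose $k$ and $A\in\mathfrak A_{[-k+1,k-1]}$ with $\|\psi-A\Omega\|\le1/10$. By (3.4),
$$Y_u=\tau^{-1}T_u(A)\in\mathfrak A_{\ge-k},\qquad X_u=T_{-u}^{-1}\tau(A)\in\mathfrak A_{\le k}.$$
Both elements have norm $\|A\|$. By (6.1), both $X_u\Omega$ and $Y_u\Omega$ lie within $1/10$ of $\psi_u$. Consequently,
$$|\omega(X_u^*Y_v)-\langle\psi_u,\psi_v\rangle|\le1/4\qquad\text{for all }u,v .$$

By Wiener's theorem, there is an infinite sequence $(u_j)$ with $|\langle\psi_{u_i},\psi_{u_j}\rangle|\le1/4$ for $i\ne j$. Then
$$|\omega(X_{u_j}^*Y_{u_j})-\omega(X_{u_i}^*Y_{u_j})|\ge1/4,\qquad i\ne j .$$
The functionals $\omega(X_{u_j}^*\,\cdot\,)$ are thus uniformly separated on $\mathfrak A_{\ge-k}$. This contradicts the compactness of (6.2). ∎

**Remark 6.3.** Every equilibrium correlation $\omega^\xi(A\,\alpha_t^\xi(B))$ is therefore an almost periodic function plus a function that tends to zero. No time average is needed.

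## 7. Absence of eigenvalues

**Hypothesis (c).** At least one of the following conditions holds.

**(c1)** For some finite $\eta>0$, the function $R$ extends holomorphically to a neighbourhood of the segment $i(-\eta,\eta)$. Moreover, $\check R(iy)/\|\check R(iy)\|$ tends to a matrix $\Pi$ of rank one as $y\uparrow\eta$.

**(c2)** For some real sequence $(u_j)$, the matrices $R(u_j)$ tend to a scalar matrix.

**Theorem 7.1.** *Under (a) and (c), $\mathcal K=\mathbb C\Omega$ for every $\beta\in\mathbb R$.*

**Proof.** Assume (c2) first. Let $A\in\mathfrak A_{[m,k]}$. The factors of index greater than $k$ are unitary and commute with $A$. Hence
$$\|T_{u_j}(A)-A\|=\|\operatorname{Ad}M_{[m,k]}(u_j)(A)-A\|\to0 .$$
If $\psi\in\mathcal K$ and $L\psi=\lambda\psi$, then (6.1) gives $e^{iu_j\lambda}U\psi\to\psi$. So $\psi$ is an eigenvector of the shift, and (2.4) forces $\psi\in\mathbb C\Omega$. Theorem 6.2 completes this case.

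Now assume (c1). We continue $T_uT_{-u}$ to imaginary $u$. On $\mathcal K$ it remains the shift by two sites. Near $u=i\eta/2$, however, it acts as an on-site automorphism on the range of a projection whose probability is bounded below. Only $\Omega$ is compatible with both behaviours.

*Step 1: continuation.* Let $W=V\otimes V$. For $0\le y<\eta/2$, put
$$G_y=\frac{\check R(2iy)}{\|\check R(2iy)\|},\qquad \tilde\Lambda_x(s,y)=G_y^{1/2}\,\Lambda_x(s+iy,s-iy)\,G_y^{-1/2}.$$
The matrix $\Lambda_x(s+iy,s-iy)$ is holomorphic near $[-s_0,s_0]\times[0,\eta/2]$, for some $s_0>0$. Each point $iy$ with $y<\eta/2$ lies in an admissible rectangle. By Lemma 3.1 and continuation in $s$, the matrix $\tilde\Lambda_x(s,y)$ is unitary for $s\in[-s_0,s_0]$. Since $G_y>0$ and $\|G_y\|=1$, the limit $\Pi$ is an orthogonal projection.

Write $\tilde\Lambda_x=\tilde\Lambda_x(0,y)$. By Lemma 3.2, the formula
$$J_y^k(X)=\lim_{n\to\infty}\operatorname{Ad}(\tilde\Lambda_n\cdots\tilde\Lambda_{k+1})\,(X)$$
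defines a unital $*$-homomorphism from $\operatorname{End}W\otimes\mathfrak A_{[m,k]}$ into $\mathfrak A$. It fixes $\mathfrak A_{[m,k]}$ and maps $\operatorname{End}W$ into $\mathfrak A_{>k}$. It also satisfies $J_y^{k-1}=J_y^k\circ\operatorname{Ad}\tilde\Lambda_k$.

Define a $*$-endomorphism $S_y$ of $\mathfrak A$ by
$$S_y(A)=J_y^k\big(\operatorname{Ad}(\tilde\Lambda_k\cdots\tilde\Lambda_m)(A)\big),\qquad A\in\mathfrak A_{[m,k]}.$$
By Lemma 3.2, $S_y(A)$ is the value at $u=iy$ of the holomorphic continuation of $T_uT_{-u}(A)$.

For $\psi\in\mathcal K$ and real $u$, (6.1) gives $\langle U^2\psi,T_uT_{-u}(A)\Omega\rangle=\langle\psi,A\Omega\rangle$. By continuation,
$$\langle U^2\psi,S_y(A)\Omega\rangle=\langle\psi,A\Omega\rangle .$$
Taking $\psi=\Omega$ shows that $S_y$ preserves $\omega$. So it induces an isometry $V_y$ of $\mathcal H$. Letting $A\Omega\to\psi$, we obtain equality in the Cauchy–Schwarz inequality. Hence
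$$V_y\psi=U^2\psi,\qquad\psi\in\mathcal K.\tag{7.1}$$

*Step 2: a lower bound on the probability.* Put $e_y^k=J_y^k(\Pi)$. We claim that
$$\liminf_{y\uparrow\eta/2}\omega(e_y^0)>0.\tag{7.2}$$

Apply Lemma 9.1 to $\Lambda_x(s+iy,s-iy)$ at $y_0=\eta/2$, and conjugate the resulting identity by $G_y^{1/2}$. This expresses $\partial_s\tilde\Lambda_x(0,y)$ as a finite combination of unitaries, with bounded scalar coefficients. So this derivative stays bounded as $y\uparrow\eta/2$.

Equation (3.2) also holds for $\tilde M=\tilde\Lambda_n\cdots\tilde\Lambda_1$. Summing it gives
$$\Big\|\Big[\sum_{x=1}^{n-1}h_x,\tilde M\Big]\Big\|\le2\,\|\partial_s\tilde\Lambda_1(0,y)\| .$$
Let $X\in\operatorname{End}W$ with $\|X\|\le1$, and put $Y_n=E(\tilde MX\tilde M^{-1})$. These local elements have norm at most one and converge to $J_y^0(X)$. Including the boundary terms $h_0$ and $h_n$, we get $\|\delta Y_n\|\le C_0$. Here $C_0$ is independent of $n$, of $X$, and of $y$ near $\eta/2$.

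Choose an orthonormal basis $w_1,\dots,w_{d^2}$ of $W$ with $\Pi=|w_1\rangle\langle w_1|$. For some $p$ we have $\omega(J_y^0(|w_p\rangle\langle w_p|))\ge d^{-2}$. Take $X=|w_1\rangle\langle w_p|$, apply (F4) to $Y_n$, and let $n\to\infty$. This gives
$$\omega(e_y^0)\ge d^{-2}\exp(-|\beta|C_0d^2),$$
which proves (7.2).

*Step 3: the boundary limit.* Choose $y_j\uparrow\eta/2$ such that $\tilde\Lambda_x(0,y_j)$ converges to a unitary $\Lambda_*$, and $\omega(e^0_{y_j})\to c>0$.

Pass to the limit in $\tilde\Lambda_xG_y^{1/2}=G_y^{1/2}\Lambda_x(iy,-iy)$. This shows that $\Lambda_*$ preserves $\operatorname{ran}\Pi\otimes V$. Being unitary on a finite dimensional space, it commutes with $\Pi$. Since $\Pi$ has rank one, $\Lambda_*\Pi=\Pi\otimes g$ for a unitary $g$ on $V$.

Let $\theta$ be the automorphism acting as $\operatorname{Ad}g$ on every site, and write $e_j=e^0_{y_j}$. The properties of $J_y^k$ give, for each fixed $k$ and each local $A$,
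$$\|e^k_{y_j}-e_j\|\to0,\qquad \|e_j(S_{y_j}(A)-\theta(A))\|\to0.\tag{7.3}$$

Recall that $e^k_{y_j}\in\mathfrak A_{>k}$. Use the first limit and (2.4), letting $j\to\infty$ and then $k\to\infty$. For every local $B$ we obtain
$$\|e_jB\Omega\|^2\to c\,\|B\Omega\|^2 .$$
Together with the second limit in (7.3), this yields
$$c^{1/2}\,\|(\theta(A)-B)\Omega\|\le\liminf_{j\to\infty}\|(S_{y_j}(A)-B)\Omega\|\tag{7.4}$$
for all local $A$ and $B$.

*Step 4: conclusion.* With $B=0$, (7.4) gives $\omega\circ\theta\le c^{-1}\omega$. Both states are shift invariant, and (2.4) implies that $\omega$ is extremal among such states. Hence $\omega\circ\theta=\omega$. Let $U_\theta$ be the corresponding unitary.

Now take $B=\tau^2(A)$ in (7.4). By (7.1), for every $\psi\in\mathcal K$,
$$c^{1/2}\,\|(U_\theta-U^2)A\Omega\|\le2\,\|A\Omega-\psi\| .$$
Thus $U_\theta^{-1}U^2\psi=\psi$.

The automorphism $\theta^{-1}\tau^2$ moves every support two sites to the right. By (2.4), the powers of $U_\theta^{-1}U^2$ converge weakly to $|\Omega\rangle\langle\Omega|$. Therefore $\psi\in\mathbb C\Omega$. ∎

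**Corollary 7.2.** *Assume (a), (b) and (c), and let $\beta\in\mathbb R$. Then $L^\xi$ is absolutely continuous on the orthogonal complement of the equilibrium vector. For every $\omega^\xi$-normal state $\varphi$ and every $A\in\mathfrak A$,*
$$\lim_{|t|\to\infty}\varphi(\alpha^\xi_t(A))=\omega^\xi(A).$$
*Every conserved element of the GNS von Neumann algebra is a scalar.*

**Proof.** The spectral statement follows from Corollary 4.2 and Theorems 6.2 and 7.1. For the rest we may take $\xi=0$, by Theorem 4.1.

The Riemann–Lebesgue lemma gives $e^{itL}\to|\Omega\rangle\langle\Omega|$ weakly. For $C,C'$ in the commutant,
$$\langle C\Omega,\alpha_t(A)C'\Omega\rangle=\langle C'^*C\Omega,e^{itL}A\Omega\rangle\to\langle C\Omega,C'\Omega\rangle\,\omega(A).$$
A KMS vector is separating, hence cyclic for the commutant. So the bounded family $\alpha_t(A)$ converges $\sigma$-weakly to $\omega(A)$. Finally, a conserved element $X$ satisfies $X\Omega\in\ker L=\mathbb C\Omega$, and is therefore a scalar. ∎

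## 8. Applications

In each example $R'$ is bounded on $\mathbb R$. So (b) places no restriction on the values of $\xi$ outside $Z$. In particular, the conclusions hold for every realization of a random sequence, with no moment or independence assumption.

### Example 1: The disordered Heisenberg and $SU(d)$ chains

Yang's matrix
$$R(u)=\frac{P+iu}{\sqrt{1+u^2}}$$
satisfies (a) and (c2). We have $h=P$ and $-iR(u)^{-1}R'(u)=P/(1+u^2)$. For $Z=2\mathbb Z$, formula (2.2) gives
$$H_0=\frac{P_{01}+(P_{01}+i\xi_1)P_{02}(P_{01}-i\xi_1)}{1+\xi_1^2},$$
which is the term $x=1$ of (1.2). Thus (1.2) is conjugate to the clean Heisenberg chain and returns to equilibrium, for every real sequence $\xi$ and every $d\ge2$.

### Example 2: The XYZ chain

Let $0\le k\le1$ and $\operatorname{snh}v=-i\operatorname{sn}(iv,k)$. Let $K'$ be the complementary complete elliptic integral, with $K'=\infty$ for $k=0$. Choose a finite $\lambda$ with $0<\lambda\le K'/2$, and put $s=\operatorname{snh}\lambda$. The condition on $\lambda$ means that $ks^2\le1$.

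Baxter's weights [Ba2, §10.4] are
$$\mathsf a=\operatorname{snh}(\lambda-v),\quad \mathsf b=\operatorname{snh}v,\quad \mathsf c=s,\quad \mathsf d=k\,\mathsf a\mathsf b\mathsf c .$$
With the Pauli matrices $\sigma^1,\sigma^2,\sigma^3$, put
$$\mathsf R(v)=\tfrac12\big[(\mathsf a+\mathsf c)+(\mathsf b+\mathsf d)\,\sigma^1\!\otimes\sigma^1+(\mathsf b-\mathsf d)\,\sigma^2\!\otimes\sigma^2+(\mathsf a-\mathsf c)\,\sigma^3\!\otimes\sigma^3\big].$$
Then $P\mathsf R$ solves the Yang–Baxter equation, and $\mathsf R(v)\mathsf R(-v)=s^2-\operatorname{snh}^2v$. Hence
$$\check R(u)=\frac{\mathsf R(-iu)}{\sqrt{s^2+\operatorname{sn}^2u}}$$
satisfies (a). It is holomorphic along $i(-\lambda,\lambda)$.

The eigenvalues of $\mathsf R$ are $\mathsf a\pm\mathsf d$ and $\mathsf c\pm\mathsf b$. At $v=\lambda$ only $\mathsf c+\mathsf b$ is non-zero. So (c1) holds with $\eta=\lambda$, and Corollary 7.2 applies to all the disordered chains (2.2).

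These R-matrices cover the whole range of couplings, apart from the isotropic and Ising cases. Put $\kappa=ks^2$. Up to an additive constant, $h=\sum_p J_p\,\sigma^p\otimes\sigma^p$, where
$$2s\,(J_1,J_2,J_3)=\Big(-(1+\kappa),\ -(1-\kappa),\ \sqrt{(1+s^2)(1+\kappa^2/s^2)}\Big).$$
Uniform rotations permute the couplings. Rotations by $\pi$ on alternate sites change two signs, and reversing $t$ and $\beta$ changes all three. So only the ratios of the moduli matter.

As $\kappa\in[0,1]$ and $s>0$ with $s^2\ge\kappa$ vary, we obtain all ratios with $|J_2|\le|J_1|\le|J_3|$ and $J_1\ne0$, except the isotropic one. That one is Example 1. Thus **every XYZ chain with at least two non-zero couplings, and each of its disordered versions, satisfies Corollary 7.2**.

This includes the regimes in which the open chain has a strong zero mode at its edge [Fe]. No such mode exists in the bulk, even in the weak closure of the observable algebra.

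### Example 3: Temperley–Lieb chains

Let $d=2\cosh\lambda\ge3$, and let $\Pi$ project onto $\sum_{p=1}^d|p\rangle\otimes|p\rangle$. The Temperley–Lieb solution [Ba2, §12.4] is
$$\mathsf R(v)=\sinh(\lambda-v)\,(1-\Pi)+\sinh(\lambda+v)\,\Pi .$$
The matrix $\check R(u)=\mathsf R(-iu)/(\sinh^2\lambda+\sin^2u)^{1/2}$ satisfies (a) and (c1), with $\eta=\lambda$. For $d=3$ the clean model is the biquadratic spin one chain.

### Example 4: Higher spin chains

Let $V$ have spin $S$, and let $\Pi_j$ project onto total spin $j$ in $V\otimes V$. The solution of [KRS] is
$$\check R(u)=\sum_{j=0}^{2S}\ \prod_{l=1}^{j}\frac{l+iu}{l-iu}\ \Pi_j .$$
It satisfies (a) and tends to $\pm P$ as $u\to\infty$. Thus (c2) holds, and Corollary 7.2 applies to the disordered Takhtajan–Babujian chains of every spin.

### Example 5: Chains with frozen vectors

The Ising matrix $\check R(u)=\exp(iu\,\sigma^3\otimes\sigma^3)$ satisfies (a). Its energy current vanishes, so $\mathcal K=\mathcal H$. Its tensor product with the matrix of Example 1 also satisfies (a). For that chain both $\mathcal K$ and $\mathcal K^\perp$ are infinite dimensional. So both parts of Theorem 6.2 occur, and (c) cannot be dropped from Theorem 7.1.

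## 9. Appendix

The following lemma was used to bound a derivative in the proof of Theorem 7.1.

**Lemma 9.1.** *Let $F(s,y)$ be a $\mathbb C^N$-valued function, holomorphic near $[-s_0,s_0]\times\{y_0\}$. There are real points $s_1,\dots,s_r\in[-s_0,s_0]$ and scalar functions $c_1,\dots,c_r$, holomorphic near $y_0$, such that*
$$\partial_sF(0,y)=\sum_{l=1}^rc_l(y)\,F(s_l,y)$$
*for $y$ near $y_0$.*

**Proof.** Let $\mathcal O$ be the ring of holomorphic germs at $y_0$. It is a principal ideal domain, and its non-zero ideals are generated by powers of $y-y_0$. Let $\mathcal M\subset\mathcal O^N$ be the submodule generated by the germs $F(s,\cdot)$, for $s\in[-s_0,s_0]$.

By the Smith normal form, $\mathcal M$ is a direct sum of ideals in a suitable basis of $\mathcal O^N$. Membership in $\mathcal M$ is therefore the vanishing of a specified family of Taylor coefficients of the coordinates in that basis.

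For $F(s,\cdot)$, each such coefficient is holomorphic in $s$ and vanishes on $[-s_0,s_0]$. Its derivative at $0$ vanishes too. Hence $\partial_sF(0,\cdot)\in\mathcal M$. ∎
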